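\documentclass[11pt]{amsart}

\usepackage{amssymb}

\title{Subdivisions of oriented matroids are balls or spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\reals}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\LL}{{\mathcal L}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\begin{abstract}
Every subdivision of an oriented matroid, realizable or not, is a PL ball or a PL sphere. Every triangulation is circuit admissible, and every combinatorial differential manifold is a PL manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the topological type of all triangulations and subdivisions of oriented matroids. Let $\M$ be an oriented matroid of rank $d\ge 1$ on a finite set $E$. We write $p\in\conv(\sigma)$ if $p\in\sigma$ or there is a circuit $C$ with $C^+=\{p\}$ and $C^-\subseteq\sigma$. A \emph{triangulation} of $\M$ is a non-empty set $T$ of bases with two properties:
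\begin{itemize}
\item[(T1)] If $b\in\sigma\in T$, then $\sigma\setminus b$ lies in a second member of $T$ or in a facet of $\M$, that is, in the zero set of a positive cocircuit.
\item[(T2)] If $\sigma,\tau\in T$ and $p\in\conv(\sigma)\cap\conv(\tau)$ in a single-element extension $\M\cup p$, then $p\in\conv(\sigma\cap\tau)$.
\end{itemize}
This definition is due to Santos \cite{OMtri}, and it includes the earlier ones of Billera and Munson \cite{BM} and of Anderson \cite{Anderson}. We identify $T$ with the simplicial complex that it generates. In a \emph{subdivision} the cells are acyclic spanning sets which need not be bases; see \cite[\S 9.6]{OMbook} and \cite{OMtri}. Our main result is the following:

\begin{theorem}
\label{thm:main}
Every subdivision of a rank $d$ oriented matroid $\M$ is a PL $(d-1)$-sphere if $\M$ is totally cyclic, and a PL $(d-1)$-ball otherwise.
\end{theorem}

If $\M$ is realized by vectors, then a subdivision is a polyhedral fan and the statement is clear. It is also known for lifting subdivisions \cite{OMbook,OMtri}. Anderson \cite{Anderson} proved it for triangulations of Euclidean oriented matroids, where extensions at the intersection points of lines and hyperplanes are available. The general case is raised in \cite{Anderson,Rambau,OMtri}, and Santos and Sturmfels \cite[\S\S 4--5]{SS} point out that not even the homotopy type was known.

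We construct no intersection points. Instead we study how $T$ meets all half-spaces at once. For $A\subseteq E$, let $T[A]$ be the subcomplex of simplices contained in $A$.

\begin{theorem}
\label{thm:half}
If $T$ is a triangulation of $\M$ and $X$ is a covector with $X^+\ne\emptyset$, then $T[X^+]$ is contractible.
\end{theorem}

The idea in the totally cyclic case is this. By induction on the rank, the homotopy type of $T[X^+]$ does not change as $X$ moves in the sphere of covectors. Hence $T$ fibers over that sphere, up to homotopy, with fiber $T[X^+]$. But $T$ and the sphere have the same dimension, and this forces a finite fiber to be contractible. So $T$ and all its links are homotopy spheres. The PL Poincar\'e theorem then supplies the inductive step for Theorem~\ref{thm:main} in every dimension except four. In dimension four we use a pencil of hyperplanes to cut $T$ into balls.

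The method settles two related problems. A simplicial complex on $E$ is \emph{circuit admissible} if there is no circuit $C$ such that $C^+$ and $C^-$ are both simplices. For vector configurations this is the usual test for proper intersection. For oriented matroids, Santos \cite[Theorem 2.4(f)]{OMtri} characterized triangulations by (T1) and a weaker condition on circuits. Rambau \cite{Rambau} showed that a key step of Anderson's proof remains valid for those triangulations which are circuit admissible.

\begin{theorem}
\label{thm:admissible}
Every triangulation of an oriented matroid is circuit admissible.
\end{theorem}

The second problem concerns the \emph{combinatorial differential manifolds} of MacPherson \cite{Mac}. These are pseudomanifolds with oriented matroids in the role of tangent spaces. The basic question of whether they are manifolds was answered in \cite{Anderson} when all the oriented matroids involved are Euclidean.

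\begin{theorem}
\label{thm:CD}
Every combinatorial differential manifold is a PL manifold.
\end{theorem}

The paper is arranged as follows. Section~\ref{sec:cycles} reduces our statements to complexes without boundary. Theorem~\ref{thm:half} is proved in Section~\ref{sec:half}, and Theorem~\ref{thm:main} in Section~\ref{sec:PL}. Sections~\ref{sec:circuits} and~\ref{sec:CD} contain the proofs of Theorems~\ref{thm:admissible} and~\ref{thm:CD}. Our notation for oriented matroids follows \cite{OMbook}.

Our starting point was the last theorem of \cite{SS}. Building on work of Dong \cite{Dong}, it gives the homotopy type of the Alexander dual of a subdivision, provided the subdivision is a ball or a sphere. Theorem~\ref{thm:main} removes that proviso. Thus, if $\M$ has $n$ elements, the Alexander dual of any subdivision other than $\{E\}$ is homotopy equivalent to $S^{n-d-2}$ when $\M$ is totally cyclic, and is contractible otherwise.

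\section{Triangulations as Cycles of Degree One}
\label{sec:cycles}

We begin by replacing (T1) and (T2) with conditions that pass easily to links. The results of this section are variants of results in \cite[Chapter 2]{OMtri}, and we include their short proofs.

All extensions are assumed to have rank $d$. An element is \emph{generic} if every circuit containing it has $d+1$ elements. For a basis $\sigma$ and $b\in\sigma$, let $Y_{\sigma,b}$ be the cocircuit which is zero on $\sigma\setminus b$ and positive on $b$. It extends uniquely to every extension of $\M$, and
\[
p\in\conv(\sigma)\quad\Longleftrightarrow\quad
Y_{\sigma,b}(p)\ge 0\ \text{ for all } b\in\sigma .
\]
An ordered basis defines the \emph{lexicographic extension} $p=[a_1,\dots,a_d]$, in which $Y(p)$ is the first non-zero sign among $Y(a_1),\dots,Y(a_d)$, for each cocircuit $Y$ of $\M$ \cite[\S 7.2]{OMbook}. This $p$ is generic. For any basis $\sigma$, the criterion above gives:
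\begin{itemize}
\item[(L1)] $p\in\conv(\{a_1,\dots,a_d\})$.
\item[(L2)] If $p\in\conv(\sigma)$, then $a_1\in\conv(\sigma)$.
\item[(L3)] If $d\ge2$ and $a_1\in\sigma$, then $p\in\conv(\sigma)$ if and only if $[a_2,\dots,a_d]\in\conv(\sigma\setminus a_1)$ in $\M/a_1$.
\end{itemize}
We shall often use that oriented matroids of rank two or of corank two are realizable.

Let $T$ be the complex generated by a non-empty set of bases. A \emph{ridge} is a simplex with $d-1$ elements. It spans a hyperplane, which has two sides. We call $T$ a \emph{cycle} of $\M$ if each ridge lies in equally many maximal simplices on its two sides. If $\chi$ is the chirotope of $\M$, this says that the chain
\[
z(T)\quad=\quad\sum_{\sigma\text{ maximal}}\chi(\sigma)\,[\sigma]
\]
has zero boundary in the augmented chain complex. We say that $\sigma$ \emph{covers} $p$ if $p\in\conv(\sigma)$.

\begin{lemma}
\label{lemma:degree}
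The number of maximal simplices of a cycle $T$ that cover $p$ is the same for all generic extensions $\M\cup p$.
\end{lemma}

\begin{proof}
Fix an ordered basis of $\M$, and use it to extend $\M\cup p$ lexicographically by an element $p'$. The number of maximal simplices covering $p'$ does not depend on $p$, so it suffices to compare $p$ with $p'$. Every circuit containing $p$ or $p'$ has $d+1$ elements. Call a ridge $\rho$ \emph{crossed} if $(\{p,p'\},\rho)$ is a circuit.

Let $\sigma$ be a maximal simplex. The restriction to $\sigma\cup\{p,p'\}$ has corank two, so we can realize it. The segment from $p$ to $p'$ meets the boundary of the cone spanned by $\sigma$ only in relative interiors of facets, and it does so transversally. The facets it meets are the crossed ridges of $\sigma$. Counting exits and entries, we get
\[
{\bf 1}_{p\in\conv(\sigma)}-{\bf 1}_{p'\in\conv(\sigma)}
\quad=\quad\sum_{b\,:\ \sigma\setminus b\text{ crossed}}Y_{\sigma,b}(p).
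\]
Now sum over $\sigma$. The terms belonging to each crossed ridge cancel, because $T$ is a cycle.
\end{proof}

We call this number the \emph{degree} of $T$. It is positive by (L1). It can be computed with the lexicographic extension given by a maximal simplex, so it is not affected by elements of $\M$ that are not vertices of $T$.

\begin{lemma}
\label{lemma:links}
Let $T$ be a cycle of $\M$, with $d\ge2$, and let $v$ be a vertex.
\begin{enumerate}
\item The link $\lk(v)$ is a cycle of $\M/v$, and $\deg\lk(v)\le\deg T$. Equality holds if every maximal simplex that covers $v$ contains $v$.
\item If $\deg T=1$, then $T$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The sides of a ridge containing $v$ are the same in $\M$ and in $\M/v$, so $\lk(v)$ is a cycle. The rest of (1) follows from (L2) and (L3) with $a_1=v$. For (2), each connected component of $T$ is a cycle, and their degrees add up to $\deg T$.
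\end{proof}

In rank one, a cycle of degree one consists of two opposite elements. In rank two it is a polygon which, in a realization of $\M$, goes once around the origin, always in the same direction and in steps of angle less than $\pi$.

Our inductions will use only local information. We call a cycle \emph{unbranched} if either $d\le2$ and it has degree one, or $d\ge3$, it is connected, and the links of all its vertices are unbranched. By Lemma~\ref{lemma:links}, \emph{every cycle of degree one is unbranched}. The converse is proved in Section~\ref{sec:circuits}. If $T$ is unbranched and $\tau$ is a non-maximal simplex, then $\lk(\tau)$ is an unbranched cycle of $\M/\tau$.

\begin{proposition}
\label{prop:cone}
Let $T$ be a triangulation of $\M$.
\begin{enumerate}
\item If $\M$ is totally cyclic, then $T$ is a cycle of degree one.
\item Otherwise, let $q$ be the opposite of any lexicographic extension $[a_1,\dots,a_d]$. Form $\widehat T$ by adding to $T$ the simplices $\rho\cup q$, for all ridges $\rho$ that lie in only one maximal simplex. Then $\widehat T$ is a cycle of degree one of $\M\cup q$, and $q$ is one of its vertices.
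\end{enumerate}
\end{proposition}

\begin{proof}
By (T2), no generic extension is covered by two maximal simplices. Two maximal simplices $\rho\cup a$ and $\rho\cup b$ on the same side of $\rho$ would both cover $[\rho,a]$. So each ridge lies in at most one maximal simplex on each side. A totally cyclic oriented matroid has no positive cocircuit, and (1) follows from (T1).

In case (2), every positive cocircuit $Y$ of $\M$ has $Y(q)=-$. Suppose that $\rho\cup a$ is the only maximal simplex containing the ridge $\rho$. By (T1), a positive cocircuit $Y_\rho$ vanishes on $\rho$. Hence $\rho\cup q$ is a basis and $\chi(q,\rho)=-\chi(a,\rho)$. It follows that $z(\widehat T)=z(T)-q*\partial z(T)$, whose boundary is zero.

Extend $\M\cup q$ lexicographically by an element $p$, using a maximal simplex of $T$. Then $p$ is covered exactly once by $T$. It is not covered by any new simplex $\rho\cup q$, since $Y_\rho(p)=+$ and $Y_\rho(q)=-$. So $\deg\widehat T=1$. Finally, if $q$ were not a vertex, then $T$ would be a cycle of $\M$ and would cover the generic extension $q$. Any positive cocircuit of $\M$ shows that it does not.
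\end{proof}

\section{Half-Spaces are Contractible}
\label{sec:half}

We recall some facts about covectors and posets. Let $\LL$ be the poset of non-zero covectors of $\M$. By the Topological Representation Theorem \cite[Chapters 4 and 5]{OMbook}, it is the face poset of an arrangement of pseudospheres in $S^{d-1}$. For $A,B\subseteq E$ put
\[
\LL(A,B)\quad=\quad\{X\in\LL\,:\,A\subseteq X^+,\ B\subseteq X^-\}.
\]
Suppose that $A$ and $B$ are disjoint and not both empty. Then:
\begin{itemize}
\item[(C1)] $\LL(A,B)$ is empty if and only if some circuit $C$ has $C^+\subseteq A$ and $C^-\subseteq B$.
\item[(C2)] If $\LL(A,B)$ is not empty, then it is contractible.
\end{itemize}
The first statement is the Farkas Lemma \cite[\S 3.4]{OMbook}. For the second, the open cells indexed by $\LL(A,B)$ make up a region of the subarrangement $A\cup B$, which is an open ball. Since $\LL(A,B)$ is an upper set of $\LL$, this ball deformation retracts to its order complex.

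Let $g:Q\to P$ be an order-preserving map of finite posets. Quillen's Theorem~A says that $g$ is a homotopy equivalence if all the posets $g^{-1}(P_{\le x})$, or all the posets $g^{-1}(P_{\ge x})$, are contractible. His Theorem~B says that if the inclusion $g^{-1}(P_{\le x})\subseteq g^{-1}(P_{\le y})$ is a homotopy equivalence whenever $x\le y$, then $g^{-1}(P_{\le x})$ is homotopy equivalent to the homotopy fiber of $g$ over $x$. See \cite[\S 1]{Quillen}. Theorem~B was applied to spheres of covectors by Anderson and Davis \cite{AD}. In their work these spheres are the fibers, while here the sphere is the base.

Let $T$ be a cycle and $\sigma$ a simplex of it, possibly empty. Let $U_\sigma$ be the subcomplex of all $\rho\in T$ with $\LL(\rho,\sigma)\ne\emptyset$. Simplices are independent, so $U_\emptyset=T$. Consider the poset
\[
Q_\sigma\quad=\quad\{(\rho,X)\,:\,\emptyset\ne\rho\in T,\ X\in\LL(\rho,\sigma)\}
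\]
with the product order, and its projection $g_\sigma:Q_\sigma\to\LL(\emptyset,\sigma)$.

\begin{lemma}
\label{lemma:incidence}
The map $(\rho,X)\mapsto\rho$ is a homotopy equivalence $Q_\sigma\to U_\sigma$. For each $X\in\LL(\emptyset,\sigma)$ it restricts to a homotopy equivalence
\[
g_\sigma^{-1}\bigl(\LL(\emptyset,\sigma)_{\le X}\bigr)\ \longrightarrow\ T[X^+].
\]
\end{lemma}

\begin{proof}
Fix a non-empty $\rho\in U_\sigma$. The poset of pairs $(\rho',X)$ with $\rho'\supseteq\rho$ deformation retracts to a copy of $\LL(\rho,\sigma)$, by the decreasing map $(\rho',X)\mapsto(\rho,X)$. The first claim follows from (C2) and Theorem~A. For the second, the increasing map $(\rho,Y)\mapsto(\rho,X)$ deformation retracts the poset of pairs with $Y\le X$ to a copy of the face poset of $T[X^+]$.
\end{proof}

The next lemma is in the spirit of classical restrictions on fibrations with finite fibers; compare \cite{Gottlieb}.

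\begin{lemma}
\label{lemma:fiber}
Let $K$ be a connected finite simplicial complex of dimension $n\ge2$. Let $g:K\to S^n$ be a map whose homotopy fiber $F$ has the homotopy type of a finite complex. Then $F$ is contractible and $g$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $G=\pi_1(K)$, and let $\widetilde K$ be the universal cover. The homotopy fiber $\widetilde F$ of $\widetilde K\to S^n$ is a regular covering of $F$ with group $G$. So it has the homotopy type of a finite-dimensional complex. It is connected, because $\widetilde K$ is connected and $S^n$ is simply connected.

Let $k$ be the largest integer with $H_k(\widetilde F)\ne0$. The Wang sequence \cite[\S 8.5]{Spanier} contains the exact piece
\[
H_{k+n}(\widetilde K)\longrightarrow H_k(\widetilde F)\longrightarrow H_{k+n-1}(\widetilde F).
\]
The last group is zero since $n\ge2$. Hence $H_{k+n}(\widetilde K)\ne0$, and $\dim\widetilde K=n$ gives $k=0$. Thus $\widetilde F$ is acyclic, and $\widetilde K\to S^n$ is a homology isomorphism of simply connected spaces. By Whitehead's theorem it is a homotopy equivalence, so $\widetilde F$ is contractible.

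A generator of $H_n(\widetilde K)\cong{\mathbb Z}$ is a top-dimensional simplicial cycle, which $G$ preserves up to sign. So $G$ acts freely on the finite non-empty set of simplices in its support, and $G$ is finite. The Euler characteristic of $\widetilde F$, which is $1$, is then $|G|$ times that of $F$. Hence $G$ is trivial.
\end{proof}

\begin{proposition}
\label{prop:half}
Let $T$ be an unbranched cycle of $\M$. Then $T[X^+]$ is contractible for every $X\in\LL$, and $T$ is homotopy equivalent to $S^{d-1}$.
\end{proposition}

\begin{proof}
We use induction on $d$. For $d\le2$, the complex $T$ is a pair of points or a polygon, and $T[X^+]$ is a point or a path. Let $d\ge3$.

We claim that for $X\le Y$ in $\LL$ the inclusion $T[X^+]\subseteq T[Y^+]$ is a homotopy equivalence. The covector $X$ vanishes on $A=Y^+\setminus X^+$. List the non-empty simplices $\tau_1,\dots,\tau_m$ of $T[A]$ in order of non-decreasing size. Let $K_j$ consist of the simplices of $T[Y^+]$ whose intersection with $A$ is one of $\emptyset,\tau_1,\dots,\tau_j$. Then $K_0=T[X^+]$ and $K_m=T[Y^+]$. With $\Lambda_j=\lk(\tau_j)[X^+]$ we have
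\[
K_j=K_{j-1}\cup(\tau_j*\Lambda_j),\qquad
K_{j-1}\cap(\tau_j*\Lambda_j)=\partial\tau_j*\Lambda_j .
\]
Now $X$ is a non-zero covector of $\M/\tau_j$, and $\lk(\tau_j)$ is an unbranched cycle of $\M/\tau_j$. By induction $\Lambda_j$ is contractible, and so are both joins. Hence each inclusion $K_{j-1}\subseteq K_j$ is a homotopy equivalence, which proves the claim.

By the claim and Lemma~\ref{lemma:incidence}, Theorem~B applies to
\[
g_\emptyset\,:\ T\simeq Q_\emptyset\ \longrightarrow\ \LL\simeq S^{d-1}.
\]
So the homotopy fiber of this map is homotopy equivalent to the finite complex $T[X^+]$, for any $X\in\LL$. Since $T$ is connected and has dimension $d-1\ge2$, Lemma~\ref{lemma:fiber} gives both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
If $\M$ is totally cyclic, combine Propositions~\ref{prop:cone} and~\ref{prop:half}. Otherwise, choose the basis in Proposition~\ref{prop:cone}(2) with $a_1\in X^+$. Write $X$ as a composition of cocircuits conforming to it, the first of which is positive on $a_1$. The same composition in $\M\cup q$ is a covector $\widehat X$ that extends $X$ and is negative on $q$. So $T[X^+]=\widehat T[\widehat X^+]$, which is contractible.
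\end{proof}

\section{The PL Type, and an Open Book in Dimension Four}
\label{sec:PL}

We first list what we need from PL topology. The only deep result is the PL Poincar\'e theorem:
\begin{itemize}
\item[(P1)] For $n\ne4$, a closed PL $n$-manifold homotopy equivalent to $S^n$ is a PL sphere. Also, a compact contractible PL $3$-manifold is a PL ball.
\end{itemize}
In dimension three this is due to Perelman (see \cite{MT}), together with \cite{Moise}. For $n\ge5$ it comes from Smale's work \cite{Smale,RS}, supplemented for $n=5$ by \cite{HM,KM}. The other facts are in \cite[Chapters 1 and 3]{RS}:
\begin{itemize}
\item[(P2)] A PL manifold that collapses to a point is a PL ball.
\item[(P3)] If two PL $n$-balls intersect in a PL $(n-1)$-ball lying in both boundaries, their union is a PL ball. If they intersect in their common boundary, their union is a PL sphere.
\item[(P4)] The closure of the complement of a PL $n$-ball in a PL $n$-sphere is a PL ball.
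\end{itemize}

\begin{proposition}
\label{prop:PL}
Every unbranched cycle $T$ is a PL $(d-1)$-sphere.
\end{proposition}

\begin{proof}
We use induction on $d$, the cases $d\le2$ being clear. The links of $T$ are PL spheres, so $|T|$ is a closed PL manifold. For $d\ne5$ we are done by Proposition~\ref{prop:half} and (P1). From now on let $d=5$.

Extend $\M$ by three generic elements, one after another, and contract them. The result is a rank two oriented matroid on $E$. Realize it by vectors $f(e)\in\reals^2$, and extend $f$ affinely over each simplex to a map $f:|T|\to\reals^2$. It has two properties:
\begin{itemize}
\item The two ends of an edge of $T$ have linearly independent images.
\item For each linear form $\ell\ne0$ on $\reals^2$, the signs of $\ell f$ on $E$ form a non-zero covector $X_\ell$ of $\M$.
\end{itemize}
Rays and sectors in $\reals^2$ will be closed, with apex $0$, and sectors will have angle strictly between $0$ and $2\pi$. A ray is \emph{critical} if it contains the image of a vertex of $T$. For a ray $R$ we call $P(R)=f^{-1}(R)$ a \emph{page}, and for a sector $K$ we call $W(K)=f^{-1}(K)$ a \emph{wedge}.

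\smallskip
\emph{Step 1: Every page is a PL $3$-manifold with boundary $f^{-1}(0)$. If the sides $R_1,R_2$ of $K$ are not critical, then $W(K)$ is a PL $4$-manifold with boundary $P(R_1)\cup P(R_2)$.}

We use a standard observation. Let $g$ be a map from a closed combinatorial manifold to $\reals^k$ which is affine on simplices. Let $x$ lie in the relative interior of $\sigma$, and suppose that $g$ maps the affine hull of $\sigma$ onto $\reals^k$. Then $g$ is a coordinate projection in suitable PL coordinates around $x$. Indeed, the points near $x$ are uniquely of the form $a+\sum_w t_w(w-x)$, with $a$ in the affine hull of $\sigma$ and $t$ in the cone over $\lk(\sigma)$. There $g=g(a)+h(t)$ with $h$ linear. Replace $a$ by $a+s(h(t))$, where $s$ is a right inverse of the linear part of $g|_\sigma$. This removes the term $h(t)$.

If $f(x)=0$, then $x$ is not a vertex, and the observation applies to $g=f$. If $f(x)\in R\setminus 0$ and $x$ is not a vertex, it applies to $g=\ell f$, where $\ell$ vanishes on $R$. This proves Step~1 except at a vertex $v$ of $T$ in a page $P(R)$.

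Near such a vertex, $P(R)$ is the cone over $\Sigma=|\lk(v)|\cap\{\ell f=0\}$. The function $\ell f$ vanishes at no vertex of $\lk(v)$. So $\Sigma$ is a closed surface, which divides the $3$-sphere $|\lk(v)|$ into the two parts
\[
D_v^{\pm}\quad=\quad|\lk(v)|\cap\{\pm\ell f\ge0\}.
\]
These deformation retract to $\lk(v)[X_\ell^{\pm}]$. As $X_\ell$ is a non-zero covector of $\M/v$, both parts are contractible by Proposition~\ref{prop:half}. The Mayer--Vietoris sequence shows that $\Sigma$ has the homology of $S^2$. So it is a $2$-sphere, as required.

\smallskip
\emph{Step 2: Let $K$ be a sector of angle less than $\pi$, with sides $R$ and $R'$, which contains no critical ray except possibly $R'$. Then $W(K)$ collapses to $P(R')$, and the inclusion $P(R)\subseteq W(K)$ is a homotopy equivalence.}

Let $\sigma$ be a simplex of positive dimension, with relative interior $\sigma^\circ$. The positive multiples of the points in $f(\sigma^\circ)$ form an open convex cone $\Gamma_\sigma$, whose boundary lies in critical rays. The set $K\setminus R'$ is connected, misses all critical rays, and is dense in $K$. Therefore
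\begin{equation}
\label{eq:cone}
\Gamma_\sigma\cap K\ne\emptyset\quad\Longrightarrow\quad K\setminus R'\subseteq\Gamma_\sigma .
\end{equation}

The polytopes $\sigma\cap W(K)$ and their faces form a polyhedral complex. By (\ref{eq:cone}), the cells not contained in $P(R')$ come in pairs, one for each $\sigma$ with $\Gamma_\sigma\cap K\ne\emptyset$. The pair consists of $\sigma\cap W(K)$ and its facet $\sigma\cap P(R)$. Any other cell containing this facet belongs to a larger simplex. Removing the pairs in order of decreasing dimension collapses $W(K)$ to $P(R')$.

Every vertex $v$ of $T$ in $W(K)$ has $f(v)\in R'\setminus0$. Let $\lambda_v$ be its barycentric coordinate. For small $\epsilon>0$, let $W'$ be the part of $W(K)$ where $\lambda_v\le1-\epsilon$ for all these vertices. It contains $P(R)$. We recover $W(K)$ from $W'$ by attaching, for each such $v$, a cone over a copy of $D_v^+$ or $D_v^-$. These bases are contractible, so $W'\subseteq W(K)$ is a homotopy equivalence.

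For each closed simplex $\sigma$, the sets $\sigma\cap P(R)\subseteq\sigma\cap W'$ are convex polytopes. If the second contains a point $x$, then $x\in\tau^\circ$ for a face $\tau$ of $\sigma$ of positive dimension. By (\ref{eq:cone}), $\tau$ meets $P(R)$. So the two polytopes are both empty or both contractible. Adding one simplex at a time, the gluing lemma for homotopy equivalences shows that $P(R)\subseteq W'$ is a homotopy equivalence.

\smallskip
\emph{Step 3: $T$ is a PL sphere.}

Choose non-critical rays $R_1,\dots,R_m,R_{m+1}=R_1$ in cyclic order, one of them opposite to $R_1$. Choose them so that the sector $K_i$ between $R_i$ and $R_{i+1}$ has angle less than $\pi$ and contains at most one critical ray. Let $R_i'$ be that ray, or any interior ray of $K_i$ if there is none. Apply Step~2 to the two halves of $K_i$. We find that $W(K_i)$ collapses to $P(R'_i)$, and that the inclusions of $P(R_i)$ and $P(R_{i+1})$ in $W(K_i)$ are homotopy equivalences.

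It follows that all these pages are homotopy equivalent to $W(H)$, where $H=\{\ell\ge0\}$ is a half-plane with side $R_1$. This wedge deformation retracts to $T[X_\ell^+]$, which is contractible by Proposition~\ref{prop:half}. By Step~1 and (P1), the pages $P(R_i)$ and $P(R_i')$ are PL $3$-balls. By Step~1 and (P2), each $W(K_i)$ is a PL $4$-ball.

For $j\le m-2$, the wedges $W(K_1\cup\dots\cup K_j)$ and $W(K_{j+1})$ intersect in the ball $P(R_{j+1})$, which lies in both boundaries. So $W(K_1\cup\dots\cup K_{m-1})$ is a PL ball, by (P3) and induction on $j$. It meets $W(K_m)$ in their common boundary, and their union $|T|$ is a PL sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $T$ be a triangulation. If $\M$ is totally cyclic, then $T$ is a PL sphere by Propositions~\ref{prop:cone} and~\ref{prop:PL}. Otherwise $\widehat T$ is a PL sphere and $T$ is the closure of the complement of the star of $q$. So $T$ is a PL ball by (P4).

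Now let $S$ be any subdivision. The faces of its cells form a regular cell complex, in which the intersection of two faces is a face. Its PL structure is that of the order complex of its face poset. Pulling the elements one after another refines $S$ to a triangulation $T$ of $\M$; see \cite[\S 9.6]{OMbook} and \cite[Remark 4.4]{OMtri}, and compare \cite[\S 5]{SS}. This means that every simplex of $T$ lies in a cell of $S$, and that $T[F]$ is a triangulation of the restriction $\M(F)$ for every non-empty face $F$ of $S$.

Each $\M(F)$ is acyclic, so $T[F]$ is a PL ball. Its boundary is the union of the balls $T[G]$ over the facets $G$ of $F$. Hence these balls decompose $|T|$ into a regular PL cell complex with the same face poset as $S$. By coning cell by cell, $|T|$ is PL homeomorphic to the order complex of that poset.
\end{proof}

\section{Circuit Admissibility via Alexander Duality}
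\label{sec:circuits}

We return to the complexes $U_\sigma$ of Section~\ref{sec:half}, now for non-empty $\sigma$. One should think of $U_\sigma$ as the part of $T$ that misses the convex hull of $\sigma$.

\begin{proposition}
\label{prop:admissible}
Every unbranched cycle $T$ is circuit admissible and has degree one.
\end{proposition}

\begin{proof}
This is clear for $d=1$. Let $d\ge2$, and assume the statement for the links of vertices. Fix a non-empty simplex $\sigma$. By Lemma~\ref{lemma:incidence}, Proposition~\ref{prop:half} and Theorem~A, we have
\[
U_\sigma\ \simeq\ Q_\sigma\ \simeq\ \LL(\emptyset,\sigma),
\]
which is contractible by (C1) and (C2). Since $T$ is a sphere, Alexander duality shows that $|T|\setminus|U_\sigma|$ is connected.

By (C1), the simplices outside $U_\sigma$ fall into two disjoint classes. The class ${\mathcal A}$ consists of those that meet $\sigma$. The class ${\mathcal B}$ consists of those $\rho$ disjoint from $\sigma$ for which some circuit $C$ has $C^+\subseteq\rho$ and $C^-\subseteq\sigma$.

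Clearly ${\mathcal A}$ is an upper set in the face poset of $T$. We claim that ${\mathcal B}$ is one too. If not, there are $\rho\in{\mathcal B}$ and $v\in\sigma$ with $\rho\cup v\in T$. The circuit $C$ witnessing $\rho\in{\mathcal B}$ restricts to a non-zero vector of $\M/v$. So $\M/v$ has a circuit with positive part in $\rho$ and negative part in $\sigma\setminus v$. Both sets are simplices of $\lk(v)$, contrary to the inductive hypothesis.

The open simplices in ${\mathcal A}$ and those in ${\mathcal B}$ thus form two disjoint open sets with union $|T|\setminus|U_\sigma|$. The first is not empty, so ${\mathcal B}=\emptyset$. As $\sigma$ was arbitrary and simplices are independent, $T$ is circuit admissible.

In particular, a maximal simplex that covers a vertex $v$ must contain it. Lemma~\ref{lemma:links} gives $\deg T=\deg\lk(v)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:admissible}]
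Apply Proposition~\ref{prop:admissible} to the cycle $T$ or $\widehat T$ of Proposition~\ref{prop:cone}. In the second case, note that $T\subseteq\widehat T$ and that circuits of $\M$ are circuits of $\M\cup q$.
\end{proof}

\section{Combinatorial Differential Manifolds are Manifolds}
\label{sec:CD}

The passage from triangulations to combinatorial differential manifolds is due to Anderson \cite{Anderson}. We give a version of it in the language of cycles, so that it is visibly free of any Euclidean hypothesis.

Let $\M$ and $\M'$ have the same rank and ground set. There is a \emph{weak map} $\M\rightsquigarrow\M'$ if their chirotopes can be chosen to agree on all bases of $\M'$. In that case, for each circuit $C$ of $\M$ there is a circuit $D$ of $\M'$ with $D^+\subseteq C^+$ and $D^-\subseteq C^-$. See \cite[\S 7.7]{OMbook}.

\begin{lemma}
\label{lemma:weak}
Let $T$ be a cycle of degree one of $\M$, and let $\M\rightsquigarrow\M'$. If the maximal simplices of $T$ are bases of $\M'$, then $T$ is a cycle of degree one of $\M'$.
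\end{lemma}

\begin{proof}
The chain $z(T)$ is the same for $\M$ and $\M'$, so $T$ is a cycle of $\M'$. The case $d=1$ is clear. For $d=2$, let $v_1,\dots,v_m$ be the vertices of the polygon $T$ in positive order. If it went around the origin more than once in $\M'$, then the sequence $\chi'(v_1,v_i)$ would contain the subsequence $+,-,+$. So would $\chi(v_1,v_i)$, which is false. For $d\ge3$, the complex $T$ is connected, and by induction each $\lk(v)$ has degree one in $\M'/v$. So $T$ is unbranched in $\M'$, and Proposition~\ref{prop:admissible} applies.
\end{proof}

We now recall the data of an $n$-dimensional combinatorial differential manifold \cite{Mac,Anderson}. One is given a pure $n$-dimensional simplicial complex $Z$, in which every $(n-1)$-simplex lies in exactly two $n$-simplices, and a regular cell complex refining $Z$. The \emph{carrier} of a cell $c$ is the smallest simplex $\Delta$ of $Z$ containing it. To each cell $c$ is assigned an oriented matroid $\M_c$ of rank $n$ on the vertices of the closed star of its carrier $\Delta$, in such a way that:
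\begin{itemize}
\item[(D1)] The vertex set of $\Delta$ has rank $\dim\Delta$.
\item[(D2)] Every simplex of the star that does not contain $\Delta$ is independent.
\item[(D3)] The convex hull of such a simplex contains no other non-loop element.
\item[(D4)] If $c$ is a face of $c'$, there is a weak map from $\M_{c'}$ to the restriction of $\M_c$ to the ground set of $\M_{c'}$.
\end{itemize}
Observe that if $c$ has carrier $\Delta$ and $\Delta\subseteq\Delta'$, then $c$ is a face of a cell with carrier $\Delta'$.

\begin{proof}[Proof of Theorem \ref{thm:CD}]
Let $c$ be a cell with carrier $\Delta$. By (D1) and (D2), $\Delta$ is the support of a circuit $C$ of $\M_c$. We first show that all entries of $C$ have the same sign. This is trivial for a vertex, and follows from (D3) for an edge. In general, the pair $\pm C$ is the same for all cells with carrier $\Delta$, by (D4) and because the open simplex is connected. Given an edge $\{u,v\}\subseteq\Delta$, we may therefore assume that $c$ has a face $c_0$ with carrier $\{u,v\}$. By (D2), the only circuits of $\M_{c_0}$ inside $\Delta$ are those with support $\{u,v\}$. So (D4) gives $C(u)=C(v)$.

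Put $\N_c=\M_c/\Delta$. The maximal simplices of $\lk(\Delta)$ are bases of $\N_c$. We claim that such a simplex $\rho$ covers no vertex $a\notin\rho$ of $\lk(\Delta)$. Suppose it does. The restriction of $\M_c$ to $\Delta\cup\rho\cup a$ has corank two. In a realization, $a$ is a non-negative combination of $\rho$ plus a linear combination of $\Delta$. By adding a multiple of the positive dependence on $\Delta$, we can make the latter coefficients non-negative with one of them zero. Then $a\in\conv(\rho\cup(\Delta\setminus u))$ for some $u\in\Delta$. This contradicts (D3), since $a$ is not a loop by (D2).

We now prove, by descending induction on $\dim\Delta\le n-1$, that $\lk(\Delta)$ is a cycle of degree one of $\N_c$. If $\dim\Delta=n-1$, the link consists of two elements in rank one, and they are opposite by the claim. Otherwise let $w$ be any vertex of $\lk(\Delta)$, and let $c'$ be a cell with carrier $\Delta\cup w$ that has $c$ as a face. For $u\in\Delta$, the set $(\Delta\setminus u)\cup w$ is a basis of $\Delta\cup w$ in both $\M_c$ and $\M_{c'}$. So (D4) gives a weak map from $\N_{c'}$ to a restriction of $\N_c/w$. By induction and Lemma~\ref{lemma:weak}, $\lk(\Delta\cup w)$ is a cycle of degree one of $\N_c/w$. As this holds for every $w$, the complex $\lk(\Delta)$ is a cycle of $\N_c$. Its degree is one, by the claim and Lemma~\ref{lemma:links}.

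By Proposition~\ref{prop:PL}, the link of every vertex of $Z$ is a PL $(n-1)$-sphere. Hence $Z$ is a PL manifold.
\end{proof}

\end{document}
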